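\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\KL}{\mathcal{D}_{\mathrm{KL}}}
\newcommand{\dTV}{d_{\mathrm{TV}}}
\newcommand{\tmix}{\tau_{\mathrm{mix}}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}

\title{Sharp Spectral Independence for Colorings with Applications\\ to Optimal Mixing with $\Delta+2$ Colors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

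\begin{abstract}
We prove that the Glauber dynamics on the proper $q$-colorings of an $n$-vertex graph of maximum degree $\Delta$ mixes in $O_\Delta(n\log n)$ steps whenever $q\ge\Delta+2$. This settles the optimal form of the mixing conjecture for colorings of bounded-degree graphs, and improves on the recent $O_\Delta(n^2)$ bound of Mizgerd. If the endpoints of an edge may also be updated together, the same bound holds for $q=\Delta+1$.

Both results follow from a sharp estimate: for every $q>\Delta$, random colorings are $\frac{q}{q-\Delta}$-spectrally independent under all pinnings. To prove it, we apply the universality principle of Anari, Jain, Koehler, Pham and Vuong to a nonlocal chain of Kempe flips, whose spectral gap is controlled by Mizgerd's three-color inequality. We also obtain a degree-free bound on the relaxation time and, on graphs of subexponential growth, strong spatial mixing and deterministic approximate counting for all $q\ge\Delta+1$.
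\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a graph with $n$ vertices and maximum degree $\Delta$, and let $\mu$ be the uniform distribution on its proper $q$-colorings. The simplest way to sample from $\mu$ is the \emph{Glauber dynamics}, which starts from any proper coloring $\sigma$ and repeats the following step.
\begin{quote}
Choose $v\in V$ uniformly at random. Replace $\sigma_v$ by a uniformly random color that appears on no neighbor of $v$.
\end{quote}
The chain is ergodic for $q\ge\Delta+2$. For $q=\Delta+1$ it may be unable to move, as on the clique $K_{\Delta+1}$. Its \emph{mixing time} $\tmix(\epsilon)$ is the number of steps needed, from the worst start, to come within total variation distance $\epsilon$ of $\mu$. On bounded-degree graphs this is $\Omega(n\log n)$ \cite{HS07}. A conjecture going back to Jerrum \cite{Jer95} predicts rapid mixing for all $q\ge\Delta+2$, and its optimal form asks for $O(n\log n)$ steps for each fixed $\Delta$.

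Two recent papers come close from different sides. Boban et al.\ \cite{BCF26} prove the $O(n\log n)$ bound when $q\ge(1+\delta)\Delta$ and $\Delta$ is large in terms of $\delta$. Mizgerd \cite{Miz26} proves polynomial mixing for all $q\ge\Delta+2$, with the bound $\Delta^{O(1)}n^2$. We prove the optimal order in $n$ throughout the range $q\ge\Delta+2$.

\paragraph{Spectral independence and its universality.}
A distribution on $[q]^V$ is \emph{$\eta$-spectrally independent} \cite{ALO20} if
\[
\Var\Big[\sum_v\varphi_v(\sigma_v)\Big]\le\eta\sum_v\Var[\varphi_v(\sigma_v)]
\]
for all functions $\varphi_v:[q]\to\R$. On bounded-degree graphs, spectral independence of all conditional distributions leads to optimal mixing \cite{CLV21}. Anari, Jain, Koehler, Pham and Vuong \cite{AJKPV24} showed that the property is universal: it follows from an optimal spectral gap for the Glauber dynamics, by inserting a linear function into the Poincar\'e inequality. A variance bound can therefore be promoted to an entropy bound, provided that it survives conditioning. We use this idea for a chain that recolors sets of unbounded size.

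\subsection{Our Results}

We work with list colorings, since this class is closed under conditioning. An \emph{instance} $(G,L)$ assigns a finite list $L(v)$ of colors to each vertex of a finite simple graph, and $\mu$ is uniform on the proper colorings with $\sigma_v\in L(v)$. The \emph{slack} of $v$ is
\[
s_v:=|L(v)|-\deg(v).
\]
Ordinary $q$-colorings have slack at least $q-\Delta$ at every vertex.

\paragraph{Sharp spectral independence.}
Our first result needs only the condition under which greedy coloring succeeds.

\begin{theorem}\label{thm:si}
If $s_v\ge1$ for all $v$, then for all functions $\varphi_v:L(v)\to\R$,
\[
\Var_\mu\Big[\sum_v\varphi_v(\sigma_v)\Big]\le\sum_v\frac{|L(v)|}{s_v}\,\Var_\mu[\varphi_v(\sigma_v)].
\]
In particular, for $q>\Delta$ the uniform distribution on $q$-colorings is $\frac{q}{q-\Delta}$-spectrally independent under every pinning.
\end{theorem}

\begin{remark}[Tightness]
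No coefficient in the inequality can be lowered. Let $G$ be a tree with all lists equal to $[q]$, where $q>\Delta$, and let $\varphi$ have variance one under the uniform law on $[q]$. Then $\Cov(\varphi(\sigma_u),\varphi(\sigma_v))=(-1/(q-1))^{\operatorname{dist}(u,v)}$. Take $\varphi_v=\pm s_v\varphi$, with signs given by the bipartition. For each $u$, the sum $\sum_v s_v(q-1)^{-\operatorname{dist}(u,v)}$ telescopes to $q$. Hence both sides of the inequality equal $q\sum_u s_u$.
\end{remark}

\paragraph{Optimal mixing.}
For a family $\cB$ of vertex sets, the \emph{$\cB$-dynamics} picks $B\in\cB$ uniformly and resamples $\sigma_B$ from its conditional law. The Glauber dynamics is the case of singletons. We write $\Var_B$ and $\Ent_B$ for the expected variance and entropy conditional on the colors outside $B$.

\begin{theorem}\label{thm:mix}
For every $q\ge2$ there is a constant $C_q$ with the following property. Let $(G,L)$ be an $n$-vertex instance whose lists have size at most $q$. Suppose that either
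\begin{enumerate}
\item[(a)] $s_v\ge2$ for all $v$, and $\cB$ consists of the singletons; or
\item[(b)] $s_v\ge1$ for all $v$, and $\cB$ consists of the singletons and the edges.
\end{enumerate}
Then the following hold.
\begin{enumerate}
\item Every $f\ge0$ satisfies the log-Sobolev and entropy factorization inequalities
\[
\Ent_\mu[f]\le C_q\sum_{B\in\cB}\Var_B[\sqrt f]\le C_q\sum_{B\in\cB}\Ent_B[f].
\]
\item The $\cB$-dynamics has $\tmix(\epsilon)\le C_q\,n\log(2n/\epsilon)$ for all $\epsilon\in(0,1)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
For every $q\ge\Delta+2$, the Glauber dynamics on proper $q$-colorings satisfies
\[
\tmix(\epsilon)=O_\Delta\big(n\log(2n/\epsilon)\big).
\]
If moreover $q\ge(1+\delta)\Delta$, the implied constant can be taken to depend only on $\delta$.
\end{corollary}

\begin{remark}[Size of the constant]
Some dependence on $\Delta$ is necessary, because there are graphs with relaxation time $\Omega(nq/(q-\Delta))$ \cite[Theorem 1.4]{Miz26}. Our proof gives $C_q=\exp(2^{O(q)})$. We do not know whether $C_q$ can be taken polynomial in $q$.
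\end{remark}

\paragraph{A degree-free relaxation time.}
For variance we get a far smaller constant, which depends only on the ratio of list size to slack.

\begin{theorem}\label{thm:gap}
Suppose that all lists have size at most $q$ and all slacks are at least $s\ge2$, and put $r=q/s$. Then every $f$ satisfies
\[
\Var_\mu[f]\le e^{O(\log^2(2r))}\sum_v\Var_{\{v\}}[f].
\]
Equivalently, the Glauber dynamics has relaxation time at most $e^{O(\log^2(2r))}n$.
\end{theorem}

The constant obtained in \cite{BCF26} is $e^{O(r^2)}$, and requires $s$ to be large in terms of $r$. The bound $\Delta^{O(1)}$ of \cite{Miz26} remains better than ours when $r$ is close to $\Delta$.

\paragraph{Downstream Applications.}
\begin{itemize}
\item \textbf{Sampling with $\Delta+1$ colors.} Case (b) of Theorem~\ref{thm:mix} gives an $O_q(n\log n)$-step sampler for all $q\ge\Delta+1$. This is the uniqueness range of the $\Delta$-regular tree \cite{Jon02}.
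\item \textbf{Strong spatial mixing.} On graphs of subexponential growth, $q$-colorings have strong spatial mixing for all $q\ge\Delta+1$ (Theorem~\ref{thm:ssm}). This covers $\mathbb Z^d$ with $q\ge2d+1$ in every dimension, and the triangular lattice with $q\ge7$.
\item \textbf{Deterministic counting.} On the same graphs and in the same range, the number of colorings has an FPTAS (Corollary~\ref{cor:fptas}).
\end{itemize}

\subsection{Techniques}

\paragraph{Universality for a nonlocal chain.}
Mizgerd \cite{Miz26} introduced a chain that swaps two colors on a two-colored component $T$, provided that $T$ is a tree, at a rate inversely proportional to $|T|$. He bounded its spectral gap by reducing to an inequality for three colors. That inequality (Lemma~\ref{lem:three}) is the deep input to this paper, and we use it as a black box.

The inequality allows arbitrary vertex masses and an arbitrary set of frozen vertices. We encode lists by frozen leaves and take the masses proportional to the slacks. Mizgerd's reduction then yields a Poincar\'e inequality with constant one for every list instance.

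We next test this inequality on linear functions, as in \cite{AJKPV24}. A flip changes a linear function by a sum of $|T|$ terms, so Cauchy--Schwarz loses a factor equal to the mass of $T$. The flip rate cancels this factor exactly. We therefore need no bound on the sizes of the trees and no comparison with the Glauber dynamics, and the resulting constant is sharp.

\paragraph{From spectral independence to local dynamics.}
For Theorem~\ref{thm:mix} we follow the scheme of Chen, Liu and Vigoda \cite{CLV21}: pin a random set of vertices until the remainder breaks into small components. Their theorem assumes that single-site moves connect every conditional distribution, which fails at slack one. We give a short direct argument that covers both cases. It uses a martingale in the style of Lu and Yau \cite{LY93} and a continuous pinning parameter, as in the localization framework of \cite{CE22}.

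For Theorem~\ref{thm:gap} we feed spectral independence back into the Poincar\'e inequality. Pinning each vertex with probability $1/(2r)$ costs only a factor of two, and it suppresses trees of size much larger than $r$ exponentially. We simulate the remaining flips by temporarily giving one vertex a third color. Such erasure moves, and random freezing, also appear in \cite{Miz26}.

\subsection{Related Work}

Jerrum \cite{Jer95} and Salas and Sokal \cite{SS97} treated $q>2\Delta$. Couplings of Kempe flips lowered the ratio $q/\Delta$ to $11/6$ \cite{Vig00}, then slightly below it \cite{CDM19}, and to $1.809$ for $\Delta\ge125$ \cite{CV25}. Contractive couplings of this kind imply spectral independence, and hence optimal mixing at bounded degree \cite{BCC22,Liu21}. On graphs of large girth, optimal mixing is known for $q\ge\Delta+3$ \cite{CLMM23}.

For large $\Delta$, Bochner inequalities lowered the ratio to about $1.741$ \cite{LO26} and then to $1+1/e$ \cite{Yan26}, before \cite{BCF26} reached $1+\delta$. Lemma 4.1 of \cite{BCF26} is the closest predecessor of Theorem~\ref{thm:si}. It gives the coefficients $1+\deg(v)/s+O_r(s^{-1/2})$ when the minimum slack $s$ is large in terms of $r$. According to \cite{BCF26,Miz26}, Shao and Shi independently proved polynomial mixing for $q\ge\Delta+2$; we have not seen their manuscript.

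The passage from a uniform spectral gap to spatial mixing on lattices is classical \cite{SZ92,DSVW04}. For colorings of amenable triangle-free graphs, strong spatial mixing was proved for roughly $q>1.763\Delta$ in \cite{GMP05}. Deterministic approximate counting on general graphs is known for $q\ge1.809\Delta$ with $\Delta\ge125$ \cite{CFG25}.

\section{Preliminaries}

From now on, every instance has $s_v\ge1$ for all $v$. Its set $\Omega$ of colorings is then nonempty. We write $q$ for an upper bound on the list sizes, so all degrees are less than $q$. A color is \emph{available} at $v$ if it lies in $L(v)$ and appears on no neighbor of $v$.

\subsection{Pinnings}

A \emph{pinning} is a proper list coloring $\tau$ of an induced subgraph $G[\Lambda]$. The conditional law $\mu^\tau$ is the uniform distribution of a new instance: delete $\Lambda$, and remove from each remaining list the colors of the pinned neighbors. List sizes do not increase and slacks do not decrease. So the hypotheses of Theorems~\ref{thm:si}, \ref{thm:mix} and \ref{thm:gap} are preserved by pinning.

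The next two lemmas are elementary. Their proofs are in Appendix~\ref{app}.

\begin{lemma}\label{lem:marginal}
For every $v$ and $c\in L(v)$, we have $p_*\le\mu(\sigma_v=c)\le1/s_v$, where $p_*:=4^{-q}$.
\end{lemma}

\begin{lemma}\label{lem:crude}
In either case of Theorem~\ref{thm:mix}, every $f\ge0$ satisfies $\Ent_\mu[f]\le q^{4n}\sum_{B\in\cB}\Var_B[\sqrt f]$.
\end{lemma}

\subsection{Variance and Entropy}

Norms and inner products are those of $L^2(\mu)$, and $\Ent[f]=\E[f\log f]-\E[f]\log\E[f]$. For $S\subseteq V$, let $P_Sf=\E[f\mid\sigma_{V\setminus S}]$. Thus $\Var_S[f]=\langle f,(I-P_S)f\rangle$ and $\Ent_S[f]=\Ent[f]-\Ent[P_Sf]$.

We use three standard facts. First, for $S'\subseteq S$,
\begin{equation}\label{eq:chain}
\Ent_S[f]-\Ent_{S'}[f]=\Ent_S[P_{S'}f],
\end{equation}
and likewise for variance. Second, $\Var_S[\sqrt f]\le\Ent_S[f]$. Third, the components $U$ of $G[S]$ are independent given $\sigma_{V\setminus S}$, so
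\begin{equation}\label{eq:tensor}
\Ent_S[f]\le\sum_U\Ent_U[f].
\end{equation}

\subsection{Kempe Trees and the Three-Color Inequality}\label{sec:kempe}

Let $H$ be a finite graph in which some vertices are \emph{marked}. Fix a proper coloring $\sigma$ of $H$ and a pair $\alpha$ of colors. A \emph{free $\alpha$-tree} is a component of $H[\sigma^{-1}(\alpha)]$ that is a tree and has no marked vertex. \emph{Flipping} such a tree $T$ swaps the two colors on $T$. This gives a proper coloring $\sigma^T$ with the same free $\alpha$-trees.

These flips partition the colorings into \emph{$\alpha$-cubes}, with one sign for each free $\alpha$-tree. On each cube, a function has a Fourier expansion
\[
f=\sum_{\cS}\hat f_\alpha(\cS)\chi_\cS ,
\]
where $\cS$ ranges over sets of free $\alpha$-trees and $\chi_\cS$ is the product of their signs.

Give each unmarked vertex a mass $m_v>0$, and let $m(T)=\sum_{v\in T}m_v$. For $\cS\ne\emptyset$, let $T_\cS$ be a member of $\cS$ of least mass, with ties broken by a fixed ordering of vertex sets. Define an operator $A_\alpha$ on each cube by
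\[
A_\alpha\chi_\emptyset=0,\qquad A_\alpha\chi_\cS=\chi_\cS/m(T_\cS)\quad(\cS\ne\emptyset).
\]
It is self-adjoint and positive semidefinite for the uniform measure.

\begin{lemma}[{Mizgerd \cite[Proposition 2.4]{Miz26}}]\label{lem:three}
Let $H$ be a finite $3$-colorable graph with arbitrary marks and positive masses. Give its proper $3$-colorings the uniform measure. Then every real function $f$ on them satisfies
\[
\Big\|\sum_\alpha A_\alpha f\Big\|^2\ge\sum_\alpha\E\sum_{\cS\ne\emptyset}\Big(\sum_{v\in T_\cS}\frac{3-\deg_H(v)}{2}\Big)\frac{\hat f_\alpha(\cS)^2}{m(T_\cS)^2}.
\]
Here $\alpha$ ranges over the three pairs of colors, and $\E$ averages over the $\alpha$-cube of a random coloring.
\end{lemma}

In \cite{Miz26}, the Fourier expansion also includes the signs of components that are not free. Averaging over those signs and using Parseval's identity gives the form above. Ties are broken there in favor of the largest value of the parenthesis, so any other rule only lowers the right side.

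No flip changes the color of a marked vertex. By extending $f$ by zero, we see that Lemma~\ref{lem:three} also holds on the set of colorings with prescribed colors at the marked vertices.

\section{Spectral Independence from Kempe Flips}

\subsection{A Poincar\'e Inequality for List Colorings}

Fix an instance $(G,L)$ and a palette of $Q\ge3$ colors that contains all the lists. For each vertex $v$ and each palette color $c\notin L(v)$, attach to $v$ a marked leaf whose color is fixed to $c$. Call the resulting graph $G^+$. Then $\Omega$ is the set of proper colorings of $G^+$ with the prescribed colors on the marked leaves, and
\begin{equation}\label{eq:degplus}
\deg_{G^+}(v)=Q-s_v\qquad(v\in V).
\end{equation}
A free $\alpha$-tree of $G^+$ is the same as a component $T$ of $G[\sigma^{-1}(\alpha)]$ that is a tree and has $\alpha\subseteq L(v)$ for all $v\in T$. Recoloring one vertex with another available color is a flip of a one-vertex free tree. Write $s(T)=\sum_{v\in T}s_v$.

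\begin{lemma}\label{lem:connect}
Flips of free trees connect $\Omega$.
\end{lemma}

\begin{proof}
We induct on $|V|$. Fix $v$. The instance $(G-v,L)$ has positive slacks, and colorings that agree off $v$ differ by at most one flip. So it suffices to realize in $G$ the flip of a free $\{a,b\}$-tree $T$ of $G-v$, where we allow the color of $v$ to change.

If $\sigma_v\notin\{a,b\}$, or if $v$ has no neighbor in $T$, then $T$ is also free in $G$. Otherwise, say $\sigma_v=a$, so that $v$ has a neighbor in $T$ colored $b$. If some color $c\ne a$ is available at $v$, then $c\ne b$. We recolor $v$ with $c$ and flip $T$.

If there is no such color, then all of the $|L(v)|-1\ge\deg(v)$ other colors in $L(v)$ appear on neighbors of $v$. The neighbors therefore have distinct colors, all in $L(v)$. So $T\cup\{v\}$ is a free $\{a,b\}$-tree of $G$, and we flip it.
\end{proof}

\begin{proposition}\label{prop:poincare}
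For every $f:\Omega\to\R$,
\[
\Var_\mu[f]\le\sum_\alpha\E\sum_{T}\frac{(f(\sigma^T)-f(\sigma))^2}{2s(T)},
\]
where $\alpha$ ranges over pairs of colors and $T$ over the free $\alpha$-trees of $\sigma\sim\mu$.
\end{proposition}

\begin{proof}
We follow the summation in \cite[Section 2.2]{Miz26}, adding marks and masses. Take $m_v=s_v/2$. Let $A=\sum_\alpha A_\alpha$, and for a triple of colors $\Gamma$ let $A_\Gamma=\sum_{\alpha\subset\Gamma}A_\alpha$.

If $\alpha$ and $\alpha'$ are disjoint, then flips for one pair do not affect the free trees of the other. So $A_\alpha$ and $A_{\alpha'}$ commute, and $\langle A_\alpha f,A_{\alpha'}f\rangle\ge0$. Two distinct intersecting pairs lie in exactly one triple, and each pair lies in $Q-2$ triples. Hence
\begin{equation}\label{eq:garland}
\|Af\|^2\ge\sum_\Gamma\|A_\Gamma f\|^2-(Q-3)\sum_\alpha\|A_\alpha f\|^2 .
\end{equation}

Fix $\Gamma$. Condition on the set $\sigma^{-1}(\Gamma)$ and on the colors outside it. What remains is a uniform proper $\Gamma$-coloring of $H=G^+[\sigma^{-1}(\Gamma)]$ with prescribed colors on the marked leaves. For $\alpha\subset\Gamma$, the free $\alpha$-trees of $H$ are those of $G^+$. We can therefore apply Lemma~\ref{lem:three} to $A_\Gamma$.

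Let $\Gamma=\alpha\cup\{c\}$, and let $T$ be a free $\alpha$-tree. Let $e_c(T)$ be the number of edges of $G^+$ from $T$ to vertices colored $c$. This number is constant on the $\alpha$-cube. Since $T$ is a tree,
\[
\sum_{v\in T}\frac{3-\deg_H(v)}2=\frac{|T|+2-e_c(T)}2 .
\]
By \eqref{eq:degplus}, we have $\sum_{c\notin\alpha}e_c(T)=Q|T|-s(T)-2(|T|-1)$. Summing over the $Q-2$ choices of $c$ gives
\[
\sum_{c\notin\alpha}\frac{|T|+2-e_c(T)}2=Q-3+m(T).
\]
Also $\|A_\alpha f\|^2=\E\sum_{\cS\ne\emptyset}\hat f_\alpha(\cS)^2/m(T_\cS)^2$. The terms with $Q-3$ thus cancel in \eqref{eq:garland}, leaving
\[
\|Af\|^2\ge\sum_\alpha\E\sum_{\cS\ne\emptyset}\frac{\hat f_\alpha(\cS)^2}{m(T_\cS)}=\langle f,Af\rangle .
\]

It follows that every nonzero eigenvalue of $A$ is at least one. By Lemma~\ref{lem:connect}, the kernel of $A$ consists of the constants. So $\Var_\mu[f]\le\langle f,Af\rangle$. To finish, use $1/m(T_\cS)\le\sum_{T\in\cS}2/s(T)$, and note that on each cube $\sum_{\cS\ni T}\hat f_\alpha(\cS)^2$ is the average of $\frac14(f(\sigma^T)-f(\sigma))^2$.
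\end{proof}

\subsection{Testing on Linear Functions}

\begin{proof}[Proof of Theorem~\ref{thm:si}]
Let $F=\sum_v\varphi_v(\sigma_v)$. We may assume that each $\varphi_v(\sigma_v)$ has mean zero. For a free $\{a,b\}$-tree $T$, Cauchy--Schwarz gives
\[
\frac{(F(\sigma^T)-F(\sigma))^2}{s(T)}\le\sum_{v\in T}\frac{(\varphi_v(a)-\varphi_v(b))^2}{s_v}.
\]

Fix $v$, and write $p_a=\mu(\sigma_v=a)$. Consider the event that $v$ lies in a free $\{a,b\}$-tree. On this event, flipping the tree is a bijection between the colorings with $\sigma_v=a$ and those with $\sigma_v=b$. So the event has probability at most $2\min(p_a,p_b)$. Proposition~\ref{prop:poincare} now gives
\[
\Var_\mu[F]\le\sum_v\frac1{s_v}\sum_{\{a,b\}\subseteq L(v)}\min(p_a,p_b)\,(\varphi_v(a)-\varphi_v(b))^2 .
\]

For $t>0$, let $L_t=\{a\in L(v):p_a\ge t\}$. The inner sum equals
\begin{align*}
\int_0^\infty\sum_{\{a,b\}\subseteq L_t}(\varphi_v(a)-\varphi_v(b))^2\,dt
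&\le\int_0^\infty|L_t|\sum_{a\in L_t}\varphi_v(a)^2\,dt\\
&\le|L(v)|\sum_ap_a\varphi_v(a)^2 .
\end{align*}
This proves the inequality. The statement about pinnings follows because pinning does not increase $|L(v)|/s_v$.
\end{proof}

Put $\eta=\max_v|L(v)|/s_v$, so that $\eta\le q$. We will also use the dual form of spectral independence: for every function $f$,
\begin{equation}\label{eq:dual}
\sum_v\Var\big[\E[f\mid\sigma_v]\big]\le\eta\Var[f].
\end{equation}
To see this, let $\psi_v=\E[f\mid\sigma_v]$, and let $X$ be the left side. Then $X=\Cov(f,\sum_v\psi_v)\le\sqrt{\Var[f]\cdot\eta X}$.

\section{Results for Local Dynamics}

\subsection{Entropic Independence and Random Pinnings}

Write $\nu_v$ for the marginal of a distribution $\nu$ at $v$.

\begin{lemma}\label{lem:ei}
Let $\kappa=2q^2/p_*^2$. Every distribution $\nu$ on $\Omega$ satisfies
\[
\sum_v\KL(\nu_v\|\mu_v)\le\kappa\,\KL(\nu\|\mu).
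\]
\end{lemma}

\begin{proof}
Let $t_v=\|\nu_v-\mu_v\|_1$ and $\Phi=\sum_vt_v^2$. Put $\varphi_v(c)=t_v\operatorname{sign}(\nu_v(c)-\mu_v(c))$ and $F=\sum_v\varphi_v(\sigma_v)$. Then $\E_\nu F-\E_\mu F=\Phi$.

Draw $\sigma\sim\nu$, and reveal its colors in an independent uniformly random order. Let $\tau_k$ be the pinning after $k$ steps, let $U_k$ be the set of unrevealed vertices, and let $Y_k=\E_\mu[F\mid\tau_k]$. Then $Y_0=\E_\mu F$ and $Y_n=F(\sigma)$.

Given $\tau_k=\tau$, write $\psi_v(c)=\E_\mu[F\mid\tau,\sigma_v=c]$. By Cauchy--Schwarz,
\[
\E[Y_{k+1}-Y_k\mid\tau_k=\tau]=\frac1{n-k}\sum_{v\in U_k}\sum_c\big(\nu^\tau_v(c)-\mu^\tau_v(c)\big)\psi_v(c)\le\sqrt{x_ky_k},
\]
where
\[
x_k=\frac1{n-k}\sum_{v\in U_k}\chi^2(\nu_v^\tau\|\mu_v^\tau),\qquad
y_k=\frac1{n-k}\sum_{v\in U_k}\Var_{\mu^\tau}[\psi_v(\sigma_v)].
\]

By Lemma~\ref{lem:marginal} and Pinsker's inequality,
\[
\chi^2(\nu^\tau_v\|\mu^\tau_v)\le\frac{\|\nu_v^\tau-\mu_v^\tau\|_1^2}{p_*}\le\frac{2}{p_*}\KL(\nu_v^\tau\|\mu_v^\tau).
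\]
The chain rule for relative entropy then gives $\sum_k\E x_k\le2\KL(\nu\|\mu)/p_*$.

Applying \eqref{eq:dual} and then Theorem~\ref{thm:si} to $\mu^\tau$ gives $y_k\le\frac{q^2}{n-k}\sum_{v\in U_k}t_v^2$. Since $U_k$ is a uniformly random set of size $n-k$, we get $\E y_k\le q^2\Phi/n$. Therefore
\[
\Phi=\sum_{k=0}^{n-1}\E[Y_{k+1}-Y_k]\le\Big(\frac{2\KL(\nu\|\mu)}{p_*}\Big)^{1/2}(q^2\Phi)^{1/2}.
\]
So $\Phi\le2q^2\KL(\nu\|\mu)/p_*$. Finally, $\KL(\nu_v\|\mu_v)\le\chi^2(\nu_v\|\mu_v)\le t_v^2/p_*$.
\end{proof}

\begin{lemma}\label{lem:sprinkle}
Let $S$ contain each vertex independently with probability $\theta\in(0,1]$. Then
\[
\Var[f]\le\theta^{-\eta}\,\E_S\Var_S[f]\qquad\text{and, for $f\ge0$,}\qquad\Ent[f]\le\theta^{-\kappa}\,\E_S\Ent_S[f].
\]
\end{lemma}

\begin{proof}
Let $h(\theta)=\E_S\Ent_S[f]$. Differentiating this polynomial and using \eqref{eq:chain},
\[
h'(\theta)=\frac1\theta\,\E_S\sum_{v\in S}\big(\Ent_S[f]-\Ent_{S\setminus v}[f]\big)=\frac1\theta\,\E_S\sum_{v\in S}\Ent_S[P_{S\setminus v}f].
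\]
Given a pinning $\tau$ of $V\setminus S$, the function $P_{S\setminus v}f$ is $\E_{\mu^\tau}[f\mid\sigma_v]$. Apply Lemma~\ref{lem:ei} to $\mu^\tau$ and $\nu\propto f\mu^\tau$, and average over $\tau$. This bounds the last sum by $\kappa\Ent_S[f]$. Hence $h'(\theta)\le\kappa h(\theta)/\theta$, and so $h(1)\le\theta^{-\kappa}h(\theta)$. For variance, use \eqref{eq:dual} in place of Lemma~\ref{lem:ei}.
\end{proof}

\subsection{Optimal Mixing}

\begin{proof}[Proof of Theorem~\ref{thm:mix}]
Take $\theta=1/(2eq^5)$ in Lemma~\ref{lem:sprinkle}. Apply \eqref{eq:tensor}, and then apply Lemma~\ref{lem:crude} to the pinned instance on each component of $G[S]$. A connected set $U$ is a component with probability at most $\theta^{|U|}$. Thus
\[
\E_S\Ent_S[f]\le\sum_{U\text{ connected}}(\theta q^4)^{|U|}\sum_{B\in\cB,\,B\subseteq U}\Var_B[\sqrt f].
\]
A vertex lies in at most $(eq)^k$ connected sets of size $k$ \cite{BCKL13}. So the coefficient of each $B$ is at most $\sum_{k\ge1}2^{-k}=1$. This proves conclusion (1) with the constant $C=\theta^{-\kappa}$.

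Let $P=|\cB|^{-1}\sum_BP_B$ be the transition operator. By convexity and conclusion (1),
\[
\Ent[Pf]\le\Ent[f]-\frac1{|\cB|}\sum_B\Ent_B[f]\le\Big(1-\frac1{C|\cB|}\Big)\Ent[f].
\]
We have $|\cB|\le qn$, and a point mass has relative entropy at most $n\log q$ with respect to $\mu$. Conclusion (2) follows from Pinsker's inequality, after enlarging the constant.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For $q\ge3\Delta$, the usual coupling argument gives the bound with an absolute constant \cite{Jer95,SS97}. For $\Delta+2\le q<3\Delta$, use Theorem~\ref{thm:mix}.

For the second statement, \cite[Theorem 1.1]{BCF26} gives $\tmix(\epsilon)\le C_\delta n\log(2n/\epsilon)$ when $q\ge(1+\delta)\Delta$ and $\Delta\ge\Delta_0(\delta)$. Only finitely many pairs $(q,\Delta)$ have $\Delta<\Delta_0(\delta)$ and $q<3\Delta$, and Theorem~\ref{thm:mix} covers them.
\end{proof}

\subsection{A Degree-Free Relaxation Time}

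In this subsection, $q$, $s$ and $r$ are as in Theorem~\ref{thm:gap}. Fix $f$. For an integer $t\ge1$, let
\[
\cE_t=\sum_\alpha\E\sum_{T:\,|T|\le t}(f(\sigma^T)-f(\sigma))^2,
\]
where $T$ ranges over free $\alpha$-trees. At most $q$ colors are available at a vertex, so
\begin{equation}\label{eq:E1}
\cE_1\le2q\sum_v\Var_{\{v\}}[f].
\end{equation}

\begin{lemma}\label{lem:double}
For every integer $t\ge1$, we have $\cE_{2t}\le19rt^2\,\cE_t$.
\end{lemma}

\begin{proof}
Consider a free $\alpha$-tree $T$ of $\sigma$ with $2\le|T|\le2t$. Choose a vertex $v\in T$ such that the components $T_1,\dots,T_j$ of $T-v$ have size at most $t$. We let $v$ and the order of these components depend only on the set $T$. Write $\alpha=\{a,b\}$ with $\sigma_v=a$.

The color $b$ is not available at $v$, so at least $s-1\ge s/2$ colors $c\notin\alpha$ are available. For each such $c$, we go from $\sigma$ to $\sigma^T$ as follows:
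\begin{enumerate}
\item recolor $v$ with $c$;
\item flip $T_1,\dots,T_j$ in order;
\item recolor $v$ with $b$.
\end{enumerate}
Each step flips a free tree of size at most $t$, and there are at most $3t$ steps. By Cauchy--Schwarz and averaging over $c$,
\[
(f(\sigma^T)-f(\sigma))^2\le\frac{6t}s\sum_c\sum_{\text{steps }\xi\to\xi'}(f(\xi')-f(\xi))^2 .
\]

We count the tuples $(\sigma,\alpha,T,c)$ whose path uses a given step $\xi\to\xi'$.
\begin{itemize}
\item If it is the first step, it determines $\sigma$, $v$, $a$ and $c$. There are at most $q$ choices for $b$.
\item If it is the last step, it determines $\sigma^T$, $v$, $b$ and $c$. There are at most $q$ choices for $a$.
\item If it flips some $T_i$, it determines $\alpha$ and $T_i$. There are at most $qt$ choices for the neighbor $v$ of $T_i$. Then $c=\xi_v$, and $T$ is the union of $v$ and the $\alpha$-components of $\xi$ adjacent to $v$. We recover $\sigma$ by undoing the flips of $T_1,\dots,T_{i-1}$ and giving $v$ the color of $\alpha$ that its neighbors do not use.
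\end{itemize}
So each step is used at most $3qt$ times. Since $\mu$ is uniform, $\cE_{2t}\le\cE_1+18rt^2\cE_t\le19rt^2\cE_t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
We have $\eta\le r$. Take $\theta=1-1/(2r)$ in Lemma~\ref{lem:sprinkle}, so that $\theta^{-\eta}\le2$. Apply Proposition~\ref{prop:poincare} to the instance obtained by pinning $V\setminus S$.

A free $\alpha$-tree of this instance has no pinned neighbor with a color in $\alpha$. It is therefore a free $\alpha$-tree of the original instance that is contained in $S$. A given set $T$ is contained in $S$ with probability $\theta^{|T|}\le e^{-|T|/(2r)}$. Grouping together the trees with $2^{k-1}<|T|\le2^k$, we obtain
\[
\Var[f]\le\frac1s\sum_\alpha\E\sum_Te^{-|T|/(2r)}(f(\sigma^T)-f(\sigma))^2\le\frac1s\sum_{k\ge0}e^{-2^k/(4r)}\,\cE_{2^k}.
\]
By Lemma~\ref{lem:double} and \eqref{eq:E1}, the right side is at most
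\[
2r\sum_{k\ge0}(19r)^k\,2^{k(k-1)}e^{-2^k/(4r)}\cdot\sum_v\Var_{\{v\}}[f].
\]
For a large absolute constant $K$, the $k$th term of the series is at most $e^{-k}$ once $k\ge K\log(2r)$. Each earlier term is at most $e^{O(\log^2(2r))}$.
\end{proof}

\section{Applications}

\subsection{Strong Spatial Mixing}

Let $\rho=1-(8q)^{-q}$, and let $B_\ell(v)$ be the ball of radius $\ell$ about $v$. We first bound the effect of a small change to one list, by the standard argument that information spreads at finite speed.

\begin{lemma}\label{lem:decay}
Suppose that $s_u\ge2$, and let $\mu'$ be obtained from $\mu$ by deleting one color from $L(u)$. Then the marginals of $\mu$ and $\mu'$ on the set of vertices at distance at least $\ell$ from $u$ are within total variation distance $2\rho^\ell$.
\end{lemma}

\begin{proof}
Assume $\ell\ge1$. Let $f$ be a mean-zero function of $\sigma_u$, and let $g$ be a mean-zero function of the colors at distance at least $\ell$ from $u$. Let $S_1,\dots,S_\ell$ be independent random sets as in Lemma~\ref{lem:sprinkle}, with $\theta=1/(8q)$. The operator $M=\E P_{S_1}$ is positive semidefinite. By that lemma, $\|M^\ell f\|\le\rho^\ell\|f\|$.

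Set $W_0=\{u\}$. Let $K_i$ be the union of the components of $G[S_i]$ that meet $W_{i-1}$ or its neighborhood, and let $W_i=W_{i-1}\cup K_i$. By induction and conditional independence,
\[
P_{S_i}\cdots P_{S_1}f=P_{K_i}\cdots P_{K_1}f,
\]
and this function depends only on $W_i$ and its neighborhood. If $W_\ell\subseteq B_{\ell-1}(u)$, then every $P_{K_i}$ fixes $g$. In that case $\langle P_{S_\ell}\cdots P_{S_1}f,g\rangle=\langle f,g\rangle$.

Otherwise, there are a self-avoiding path $u,u_1,\dots,u_\ell$ and times $1\le i_1\le\dots\le i_\ell\le\ell$ with $u_j\in S_{i_j}$ for all $j$. This has probability at most $(4q\theta)^\ell=2^{-\ell}$. Hence
\[
|\langle f,g\rangle|\le|\langle M^\ell f,g\rangle|+2\cdot2^{-\ell}\|f\|\|g\|\le3\rho^\ell\|f\|\|g\|.
\]
By Lemma~\ref{lem:marginal}, $\mu'$ is $\mu$ conditioned on an event about $\sigma_u$ of probability at least $1/2$. Take $f$ to be the centered indicator of that event, and $g$ the centered indicator of any event about the distant colors. Both have norm at most $1/2$, and the lemma follows.
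\end{proof}

We will change boundary conditions one edge at a time. An edge from an unpinned vertex $u$ to a pinned vertex forbids one color at $u$. All slacks stay positive however these forbidden colors are chosen, and ignoring the edge makes the slack of $u$ at least two. So changing the color forbidden by one edge takes at most two of the comparisons in Lemma~\ref{lem:decay}.

\begin{theorem}\label{thm:ssm}
Consider proper $q$-colorings of a finite graph with $q\ge\Delta+1$. Let $\tau,\tau'$ be pinnings of the same set $\Lambda$, and let $v\notin\Lambda$. If $\tau$ and $\tau'$ agree on $\Lambda\cap B_{\ell-1}(v)$, where $\ell\ge1$, then
\[
\dTV(\mu_v^\tau,\mu_v^{\tau'})\le8q\,|B_\ell(v)|\,\rho^\ell .
\]
\end{theorem}

\begin{proof}
By conditioning further and using convexity, we may assume that every vertex outside $B_{\ell-1}(v)$ is pinned. The two instances then differ on at most $q|B_\ell(v)|$ boundary edges. The unpinned endpoint of each is at distance at least $\ell-1$ from $v$. Changing one edge moves the marginal at $v$ by at most $4\rho^{\ell-1}\le8\rho^\ell$.
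\end{proof}

If $\sup_v|B_\ell(v)|=e^{o(\ell)}$, the bound decays exponentially in $\ell$. This is strong spatial mixing. It implies that an infinite graph with such growth has a unique Gibbs measure on its $q$-colorings.

\subsection{Deterministic Counting}

A spin system is \emph{$C$-coupling independent} if changing one pinned spin moves the conditional law by at most $C$ in the Wasserstein distance for the Hamming metric. Here pinnings need not be proper. Chen, Feng, Guo, Zhang and Zou \cite[Theorem 1]{CFG25} give an FPTAS for spin systems with constant degree, constant $q$, constant $C$ and a constant lower bound on nonzero conditional marginals. They require the system to be permissive, meaning that the conditional law is defined for every pinning, proper or not.

\begin{corollary}\label{cor:fptas}
Fix $q$ and a function $g(\ell)=e^{o(\ell)}$. There is an FPTAS for the number of proper $q$-colorings of graphs that satisfy $\Delta\le q-1$ and $|B_\ell(v)|\le g(\ell)$ for all $v$ and $\ell$.
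\end{corollary}

\begin{proof}
Permissiveness follows from positive slack, and the marginal bound from Lemma~\ref{lem:marginal}. For coupling independence we use a recursive coupling, in the spirit of \cite{GMP05}. Let $W$ be the largest Wasserstein distance between $\mu$ and $\mu'$ as in Lemma~\ref{lem:decay}, over all instances on induced subgraphs of $G$ with lists in $[q]$.

Choose $\ell\ge1$ with $4qg(\ell)\rho^\ell\le1/2$. Couple the colors on the sphere of radius $\ell$ about $u$ in $G$ so that they agree with probability at least $1-2\rho^\ell$. If they agree, couple the exterior identically. If they do not, the two exterior instances differ on at most $qg(\ell)$ boundary edges, and each edge costs at most $2W$. Hence
\[
W\le g(\ell)+4qg(\ell)\rho^\ell\,W,
\]
which gives $W\le2g(\ell)$. Changing one pinned color affects fewer than $q$ edges. So the system is $(1+4qg(\ell))$-coupling independent.
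\end{proof}

\appendix
\section{Deferred Proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:marginal}]
Given all other colors, $\sigma_v$ is uniform on at least $s_v$ colors. This gives the upper bound.

For the lower bound, let $y_c$ be the probability that no neighbor of $v$ has color $c$ in a uniform coloring of $(G-v,L)$. Then $\mu(\sigma_v=c)=y_c/\sum_{c'\in L(v)}y_{c'}\ge y_c/q$. Condition on the neighbors avoiding $c$ one at a time. When a neighbor's turn comes, it still has slack at least two in $G-v$. So it avoids $c$ with conditional probability at least $1/2$. Hence $y_c\ge2^{-q}$, and $2^{-q}/q\ge4^{-q}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:crude}]
We first check that updates of blocks in $\cB$ connect $\Omega$. To reach a target coloring $\xi$, process the vertices in order. Let $v$ be the next vertex, and let $c=\xi_v$. A neighbor $u$ of $v$ that currently has color $c$ has not yet been processed, because $\xi$ is proper. We remove $c$ from $u$ as follows.
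\begin{itemize}
\item In case (a), recolor $u$ with another available color.
\item In case (b), update the edge $uv$. At least two colors of $L(u)$ are unused by the neighbors of $u$ other than $v$. Give $u$ one of them that differs from $c$, and then give $v$ any available color.
\end{itemize}
Once no such neighbor remains, give $v$ the color $c$.

Now let $N=|\Omega|\le q^n$ and $g=\sqrt f$. For each $B$, the sum of $(g(\sigma)-g(\sigma'))^2$ over unordered pairs that agree off $B$ is at most $N^2\Var_B[g]$. Join a maximizer of $g$ to a minimizer by a simple path of block updates. This path has fewer than $N$ steps, so Cauchy--Schwarz gives
\[
4\Var[g]\le(\max g-\min g)^2\le N^3\sum_{B\in\cB}\Var_B[g].
\]
Finally, if $f$ is not identically zero, then
\[
\Ent[f]\le\frac{\Var[f]}{\E f}\le\frac{4\max f}{\E f}\Var[g]\le4N\Var[g]. \qedhere
\]
\end{proof}

\end{document}
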